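\documentclass[10pt]{article}
\usepackage{amsthm,amsmath,amssymb}

\newtheorem{theo}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}

\title{Poisson statistics for the spectra of Lam\'e operators}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\hrule
\begin{abstract}
\noindent The Lam\'e equation governs the energy levels of the quantum asymmetric top and, after the insertion of a weight, the Laplace spectra of ellipsoids and other Liouville spheres. These systems are integrable, and Berry and Tabor conjectured in 1977 that the levels of a typical integrable system look locally like a Poisson process. We prove that the energies formed from the Van Vleck zeros of all orders have Poisson pair correlation for almost every position of the singular points. This covers almost every asymmetric top. We then prove the full Poisson law, including the exponential distribution of gaps, in each symmetry class of almost every real analytic Liouville sphere.
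\vskip 10pt \hrule \vskip 10pt
\end{abstract}

\section{Introduction}

Fix numbers $0<\alpha_1<\alpha_2<\alpha_3$ and $\rho_1,\rho_2,\rho_3>0$, and put $\rho=\rho_1+\rho_2+\rho_3$ and $A(x)=\prod_j(x-\alpha_j)$. The \textit{Lam\'e equation}
\begin{equation}\label{lame}
A(x)\Big(\phi''+\sum_{j=1}^3\frac{2\rho_j}{x-\alpha_j}\,\phi'\Big)=\mu(x-\nu)\phi
\end{equation}
can have a polynomial solution of degree $k\ge1$ only if $\mu=\mu_k=k(k-1+2\rho)$. By theorems of Heine, Stieltjes and Van Vleck it then has one for exactly $k+1$ values $\nu_1^{(k)}<\dots<\nu_{k+1}^{(k)}$ of $\nu$, all in $(\alpha_1,\alpha_3)$. These are the \textit{Van Vleck zeros of order $k$}.

Borcea and Shapiro \cite{BS} found their limiting density; see \cite{MR,Sh} for complex singular points and for equations of higher order. Bourget, McMillen and Vargas \cite{BMV} took up the question of how zeros of different orders are related. They proved that those of orders $k$ and $k+1$ interlace, and Br\"and\'en \cite{Br} generalized this. Interlacing concerns the scale $1/k$. We study the same question for all orders at once and on the scale $1/k^2$, by merging the \textit{Van Vleck energies}
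\begin{equation}\label{energies}
\mu_k\nu_i^{(k)},\qquad k\ge1,\quad 1\le i\le k+1,
\end{equation}
into one sequence. For $\rho_j\in\{1/4,3/4\}$ this is, up to an affine map, the spectrum of the quantum asymmetric top in one symmetry class \cite{AB,GV}.

Let $E_1\le E_2\le\cdots$ be a sequence of \textit{density} $c>0$, meaning that $\#\{j:E_j\le T\}\sim cT$. It has \textit{Poisson pair correlation} if, for every bounded interval $I$,
\begin{equation}\label{pair}
\lim_{T\to\infty}\frac1T\,\#\{(i,j):i\ne j,\ E_i\le T,\ E_j-E_i\in I\}=c^2|I|.
\end{equation}
It has \textit{Poisson statistics} if, for $t$ uniform in $[0,T]$, the point process $\{E_j-t\}$ converges in law to the Poisson process of intensity $c$. In that case the probability that $(t,t+L]$ is empty, which is $T^{-1}\sum_{E_j\le T}(E_{j+1}-E_j-L)_++o(1)$, tends to $e^{-cL}$. The sums are convex in $L$, so we may differentiate and obtain the gap law
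\begin{equation}\label{gaps}
\lim_{N\to\infty}\frac1N\,\#\{j\le N:E_{j+1}-E_j>L\}=e^{-cL},\qquad L>0.
\end{equation}

Berry and Tabor \cite{BT} conjectured that the desymmetrized spectrum of a typical integrable system has Poisson statistics; see the survey \cite{Ma1}. Sarnak \cite{Sa} proved \eqref{pair} for almost every flat two-torus. Eskin, Margulis and Mozes \cite{EMM} and Marklof \cite{Ma2} proved it for explicit homogeneous and inhomogeneous quadratic forms. VanderKam \cite{Va} obtained finitely many higher correlations for flat tori of large dimension, and Zelditch \cite{Ze} treated pair correlation for integrable quantum maps. The closest earlier work on the full Poisson law is that of Sinai \cite{Si} and Major \cite{Mj}, who proved it for the lattice points in a thin strip along a random curve. Their hypotheses exclude smooth curves (see \cite{Ma1}, and \cite{KMS} for the relation to Liouville surfaces). To our knowledge \eqref{gaps} has not been established for the Laplacian of any smooth surface.

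We prove two theorems on these questions. The first, in \S3, is that \textit{the Van Vleck energies have Poisson pair correlation for almost every $(\alpha_1,\alpha_2,\alpha_3)$}. The second, in \S4, concerns the analytic metrics on the sphere whose Laplacian separates in Lam\'e's coordinates. They depend on one function $s$, with $s=1$ for the round sphere and $s=\sqrt x$ for the ellipsoid. We show that \textit{after an arbitrarily small random analytic perturbation of any $s$, the spectrum in each symmetry class almost surely has Poisson statistics}. This is the Berry--Tabor conjecture for these surfaces, with ``typical'' understood in the sense of measure. Both theorems rest on a counting lemma proved in \S2. The last section contains remarks and a conjecture.

\section{Close levels in a family of spectra}

Our levels will be close to the values of a homogeneous function on two shifted lattices. Let $X$ be the disjoint union of two copies of $(0,1)$. Attach a translate of $\Z^2$ to each copy, and let $P$ be the disjoint union of the parts of these translates in the open positive quadrant. For $p\in P$ put
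\[ r(p)=p_1+p_2,\qquad \theta(p)=p_1/r(p), \]
with $\theta(p)$ in the corresponding copy. Let $h=e^{2g}$ be smooth on an open set $W\subset X\times\R^\ell$, and set $H(p,a)=r(p)^2h(\theta(p),a)$. The gradient in the parameter $a$ is written $\nabla$.

Fix $n\ge1$. For a function $F$ of $\tau>0$, $\theta=(\theta_0,\dots,\theta_n)\in X^{n+1}$, $y\in\R^n$ and $a$, define the following functions of $a$:
\begin{align*}
M_R(F)&=\frac1{R^2}\sum F\Big(\frac{r(q)}R,\ \theta(q),\theta(p^1),\dots,\theta(p^n),\ \big(H(p^i,a)-H(q,a)\big)_{i=1}^n,\ a\Big),\\
M(F)&=\int F(\tau,\theta,y,a)\,\tau\,d\tau\,d\theta_0\prod_{i=1}^n\frac{d\theta_i\,dy_i}{2h(\theta_i,a)}.
\end{align*}
The sum is over distinct $q,p^1,\dots,p^n\in P$ at which $H$ is defined. We call $(\theta,a)$ \textit{$\epsilon$-regular} if
\begin{itemize}
\item[(i)] the ball of radius $\epsilon$ about each $(\theta_i,a)$ lies in $W$, and on it $h$, $1/h$ and the derivatives of $g$ of orders $1,2,3$ are bounded by $1/\epsilon$;
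\item[(ii)] the matrix with the $2n$ rows
\begin{equation}\label{rows}
\nabla g(\theta_i,a)-\nabla g(\theta_0,a),\qquad \partial_\theta\nabla g(\theta_i,a)\qquad(1\le i\le n)
\end{equation}
has a minor of order $2n$ and of modulus at least $\epsilon$.
\end{itemize}

The lemma below is a second moment estimate in the parameter, as in \cite{Sa}. It compares two scales by transversality, in the manner of the projection theorems of \cite{PS}. We take second moments only within very thin sectors of points $q$. This is why $2n$ parameters suffice, which will be essential in \S3.

\begin{lemma}\label{count}
Let $0<\epsilon<1/2$ and $R\ge1$. Suppose that $|F|$ and the Lipschitz constant of $F$ are at most $1/\epsilon$, and that $F$ vanishes unless $\epsilon\le\tau\le1/\epsilon$, $|y|\le1/\epsilon$, $|a|\le1/\epsilon$ and $(\theta,a)$ is $\epsilon$-regular. Then
\[ \int|M_R(F)-M(F)|\,da\le C\epsilon^{-C}R^{-1/20}, \]
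where $C$ depends only on $n$ and $\ell$.
\end{lemma}

\begin{proof}
In this proof the constants in $\lesssim$ and $O(\cdot)$ have the form $C\epsilon^{-C}$. The integral is trivially $\lesssim R^{2n}$, so we may assume that $R$ exceeds any fixed power of $1/\epsilon$. All lattice points that occur then satisfy $R\lesssim r\lesssim R$. Regularity forces the $\theta_i$ to be distinct, so distinctness need not be imposed in the sum.

\textit{Step 1: Localization.} By a Lipschitz partition of unity with $\lesssim1$ terms, we may assume that in the variables $(\theta,a)$ the function $F$ has compact support in a product $J_0\times\dots\times J_n\times B$ of open intervals and an open cube. We take their sides to be $\epsilon^{C_1}$, and the product to contain an $\epsilon$-regular point. Freezing the coordinates of $a$ that do not enter the minor in (ii) at that point, we may assume $\ell=2n$. Let $N$ be the matrix \eqref{rows} there, so that $\|N^{-1}\|\le C\epsilon^{-2n}$. For $C_1$ large, the matrix \eqref{rows} stays within $1/(4\|N^{-1}\|)$ of $N$ on the whole product.

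\textit{Step 2: A coarser scale.} Put $\delta=R^{-2}$, $\Delta=R^{-1/2}$ and
\[ \Phi_i(a)=\tfrac12\log\frac{H(p^i,a)}{H(q,a)}=\log\frac{r(p^i)}{r(q)}+g(\theta_i,a)-g(\theta_0,a), \]
where $\theta_0=\theta(q)$ and $\theta_i=\theta(p^i)$. Let $G(\tau,\theta,z,a)$ be obtained from $F$ by the substitution $y_i=R^2\tau^2h(\theta_0,a)(e^{2\delta z_i}-1)$. Then $|G|$ and its Lipschitz constant are $\lesssim1$, and $|z|\lesssim1$ on its support. For $\sigma\in\{\delta,\Delta\}$ and $\mathbf p=(p^1,\dots,p^n)$ let
\[ T_\sigma(q,\mathbf p;a)=(\delta/\sigma)^n\,G\big(r(q)/R,\theta,\Phi(a)/\sigma,a\big). \]
Thus $M_R(F)=R^{-2}\sum T_\delta$.

The sum of $T_\Delta$ over $\mathbf p$ is a Riemann sum. Each $p^i$ ranges over a strip meeting $\lesssim R^2\Delta$ unit squares, and across one square the factor $G$ varies by $\lesssim1/(R\Delta)$. The area element is $H(q,a)e^{2\Phi_i}\,d\Phi_i\,d\theta_i/h(\theta_i,a)$. Hence
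\[ \sum_{\mathbf p}T_\Delta=\int F\prod_{i=1}^n\frac{d\theta_i\,dy_i}{2h(\theta_i,a)}+O(R^{-1/2}), \]
and summing over $q$ gives $R^{-2}\sum T_\Delta=M(F)+O(R^{-1/2})$. With $Z_q=\sum_{\mathbf p}(T_\delta-T_\Delta)$, it remains to prove
\begin{equation}\label{goal}
\Big\|\sum_qZ_q\Big\|_{L^2(B)}\lesssim R^{2-1/20}.
\end{equation}

\textit{Step 3: Products of two terms.} Take $(q,\mathbf p)$ and $(q',\mathbf p')$ with directions in $\prod J_i$ and with $|\theta_0-\theta_0'|\le R^{-3/2}$. Primes refer to the second tuple. Put
\[ t_i=\theta_i'-\theta_i,\qquad d_i=\big|p^i/r(q)-p'^i/r(q')\big|. \]
Define functions on $B$ by $u_i=\Phi_i$ and
\[ v_i=(\Phi_i'-\Phi_i)/t_i\ \text{ if }|t_i|\ge R^{-5/4},\qquad v_i=\partial_\theta g(\theta_i,a)\ \text{ otherwise}. \]
In the first case $\nabla v_i$ is an average of $\partial_\theta\nabla g$ over a part of $J_i$, plus $O(R^{-1/4})$. So the derivative of $a\mapsto(u,v)$ is within $1/(2\|N^{-1}\|)$ of $N$ on the convex set $B$. This map is therefore a diffeomorphism onto its image. The Lipschitz constants of the map, of its inverse and of their Jacobians are $\lesssim1$.

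Suppose that $T_\sigma T'_{\sigma'}$ is not identically zero, and by symmetry that $\sigma\le\sigma'$. On its support $|\Phi_i|\lesssim\sigma$ and $|\Phi_i'|\lesssim\sigma'$, and subtraction gives
\begin{equation}\label{dist}
d_i\lesssim|t_i|+R^{-3/2}+\sigma'.
\end{equation}
On the support, $u_i$ lies in an interval of length $\lesssim\sigma$. Also $v_i$ lies in an interval of length $\lesssim1$, and of length $\lesssim\sigma'/|t_i|$ when $|t_i|\ge R^{-5/4}$. If $d_i\ge R^{-6/5}$, then \eqref{dist} shows that either $\sigma'\gtrsim d_i$, or else $|t_i|\gtrsim d_i$ and hence $|t_i|\ge R^{-5/4}$. In both cases the interval for $v_i$ has length $\lesssim\sigma'/d_i$. Consequently
\begin{equation}\label{abs}
\int|T_\sigma T'_{\sigma'}|\,da\lesssim\prod_{i=1}^n\delta^2K(d_i),\qquad
K(d)=\begin{cases}1/d,&d\ge R^{-6/5},\\ R^2,&d<R^{-6/5}.\end{cases}
\end{equation}

There is cancellation when all $d_i\ge R^{-1/4}$. Unless all four products $T_\sigma T'_{\sigma'}$ vanish, \eqref{dist} then gives $|t_i|\gtrsim d_i$ for every $i$. Let $\Gamma(z,z',u,v)$ be the product of the two factors $G$, evaluated at $(z,a)$ and $(z',a)$, with $|\det\partial a/\partial(u,v)|$. Extend it by zero when $(u,v)$ is outside the image of $B$. Its Lipschitz constant is $\lesssim1$. The variables $z=\Phi/\sigma$ and $z'=\Phi'/\sigma'$ give, for all four choices of $\sigma,\sigma'$,
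\begin{align*}
\int T_\sigma T'_{\sigma'}\,da&=\frac{\delta^{2n}}{\prod|t_i|}\int\Gamma\Big(z,z',\sigma z,\Big(\frac{\sigma'z_i'-\sigma z_i}{t_i}\Big)_i\Big)\,dz\,dz'\\
&=\frac{\delta^{2n}}{\prod|t_i|}\Big(\int\Gamma(z,z',0,0)\,dz\,dz'+O(R^{-1/4})\Big).
\end{align*}
The main term does not depend on $\sigma,\sigma'$, so
\begin{equation}\label{cancel}
\Big|\int(T_\delta-T_\Delta)(T'_\delta-T'_\Delta)\,da\Big|\lesssim R^{-1/4}\prod_{i=1}^n\delta^2K(d_i).
\end{equation}

\textit{Step 4: Summation over $\mathbf p$ and $\mathbf p'$.} Consider the sum of $\delta^2K(d_i)$ over one pair $p=p^i$, $p'=p'^i$. The points $p'/r(q')$ lie on a grid of mesh $1/r(q')$. Hence the terms with $R^{-6/5}\le d_i<D$ contribute $\lesssim D+R^{-4/5}$. The terms with $d_i<R^{-6/5}$ contribute $R^{-2}m(q,q')$, where $m(q,q')$ is their number. Each $p$ occurs in at most one of them, so $m(q,q')\lesssim R^2$. As $d_i\lesssim1$ always, the whole sum is $\lesssim1$. Using \eqref{cancel} when all $d_i\ge R^{-1/4}$, and \eqref{abs} otherwise, we find
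\begin{equation}\label{cov}
\Big|\int Z_qZ_{q'}\,da\Big|\lesssim R^{-1/4}+R^{-2}m(q,q')\lesssim1.
\end{equation}

Put $\zeta=r(q')/r(q)$, and write $\|\cdot\|$ for the distance to $\Z$. Call $(q,q')$ \textit{resonant} if $\|b\zeta\|<1/R$ for some integer $1\le b\le R^{1/10}$. We claim that otherwise $m(q,q')\lesssim R^{2-1/10}$.

A pair counted by $m(q,q')$ has $|\zeta p-p'|\le\gamma$, where $\gamma\lesssim R^{-1/5}$. Its first coordinate gives an integer $j$, in an interval of length $L\lesssim R$, such that $\|\zeta j+c_0\|\le\gamma$ for a fixed $c_0$. It suffices to show that there are $\lesssim R^{9/10}$ such $j$. This is clear if any two differ by more than $R^{1/10}$. If two differ by $b\le R^{1/10}$, then $\omega=\|b\zeta\|$ lies in $[1/R,2\gamma]$. Along a residue class modulo $b$, the point $\zeta j$ moves around $\R/\Z$ in steps of length $\omega$. It visits the target arc at most $L\omega/b+2$ times, for at most $4\gamma/\omega$ steps each time. The total over all classes is at most $4\gamma L+8b\gamma/\omega\lesssim R^{9/10}$, as claimed.

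\textit{Step 5: Summation over $q$.} Divide $J_0$ into $\lesssim R^{3/2}$ intervals $S$ of length at most $R^{-3/2}$. Let $N_S$ be the number of relevant $q$ with $\theta(q)\in S$, so that $\sum N_S\lesssim R^2$. For a given $q$, resonance confines $r(q')$ to within $O(1)$ of one of $\lesssim R^{1/5}$ numbers $jr(q)/b$. The values of $r(q')$ lie in a translate of $\Z$, and each belongs to at most one $q'$ with $\theta(q')\in S$. Thus \eqref{cov} gives
\[ \Big\|\sum_{\theta(q)\in S}Z_q\Big\|_{L^2(B)}\lesssim N_SR^{-1/20}+N_S^{1/2}R^{1/10}. \]
By the Cauchy--Schwarz inequality $\sum N_S^{1/2}\lesssim R^{7/4}$, and \eqref{goal} follows.
\end{proof}

We now allow infinitely many parameters. Give $\Xi=[-1,1]^{\mathbb N}$ the product topology and the product of the uniform probability measures. Let $W\subset X\times\Xi$ be open, with slices $W_\xi\subset X$. Let $h=e^{2g}$ have continuous partial derivatives of all orders on $W$. Suppose that a sequence of levels is given for each $\xi\in\Xi$, and that the following hold for each $\xi$.
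\begin{itemize}
\item[(H1)] The sequence has density $c=\int_{W_\xi}d\theta/(2h)\in(0,\infty)$.
\item[(H2)] There is a continuous function $\tilde h$ on $W_\xi$ such that, for each compact $K\subset W_\xi$, the points $p\in P$ with $\theta(p)\in K$ and $r(p)$ large label distinct terms $E_p$ of the sequence, and
\[ E_p=H(p,\xi)+\tilde h(\theta(p))+o(1). \]
\item[(H3)] For any distinct $\theta_1,\dots,\theta_m\in W_\xi$, the $3m$ vectors $\partial_\theta^j\nabla g(\theta_i,\xi)\in\R^{\mathbb N}$, $j=0,1,2$, are linearly independent.
\end{itemize}

When $h$ is smooth, lattice points with nearby directions have strongly dependent levels, and we cannot control the high moments of the number of levels in a window. The next proof avoids these moments. It uses only tuples in which at most two directions are close.

\begin{theo}\label{criterion}
Under {\rm(H1)--(H3)} the sequence has Poisson statistics for almost every $\xi$.
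\end{theo}

\begin{proof}
We first show that almost every $\xi$ has the following property. Let $n\ge1$, and let $J_0,\dots,J_n$ be open intervals with rational endpoints and compact closures in $W_\xi$. Suppose the closures are pairwise disjoint, except that $J_0=J_1$ is allowed. Then
\begin{equation}\label{vague}
M_R(F)\to M(F)\qquad(R\to\infty)
\end{equation}
for every continuous $F(\tau,\theta,y)$ with compact support in $(0,\infty)\times\prod J_i\times\R^n$.

By countability we may fix the $J_i$ and confine $\xi$ to a closed box $\mathcal B$, defined by finitely many coordinates, with $\overline{J_i}\times\mathcal B\subset W$. We treat the case $J_0=J_1$. In the other case all points are uniformly regular and the cutoff below is not needed. By (H3) the vectors $\nabla g(\theta_i)$ and $\partial_\theta\nabla g(\theta_i)$, $1\le i\le n$, together with the divided difference $\nabla g[\theta_1,\theta_1,\theta_0]$, are independent at every point of $\prod\overline{J_i}\times\mathcal B$. By compactness they remain so when truncated to the first $\ell$ coordinates, for some $\ell$. Call these coordinates $a$ and freeze the others. By Fubini's theorem it is enough to treat almost every $a$ in a compact subset of the interior of its box. Near this subset $(\theta,a)$ is $c_1|\theta_0-\theta_1|^2$-regular for a constant $c_1>0$, because
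\[ \nabla g(\theta_0)-\nabla g(\theta_1)=(\theta_0-\theta_1)\,\partial_\theta\nabla g(\theta_1)+(\theta_0-\theta_1)^2\,\nabla g[\theta_1,\theta_1,\theta_0]. \]

Let $F$ be Lipschitz, and let $\eta>0$ be small. With a cutoff in $|\theta_0-\theta_1|$ write $F=F_1+F_2$, where $|\theta_0-\theta_1|\ge R^{-\eta}$ on the support of $F_1$ and $|\theta_0-\theta_1|\le2R^{-\eta}$ on that of $F_2$. Lemma \ref{count}, applied to $F_1$ times a cutoff in $a$, shows that $M_R(F_1)-M(F_1)$ is $O(R^{C\eta-1/20})$ in $L^1(da)$. Clearly $M(F_2)=O(R^{-\eta})$.

A nonzero term of $M_R(F_2)$ has $\Phi_i=O(R^{-2})$ for all $i$, where
\[ \Phi_1=\log\big(r(p^1)/r(q)\big)+(\theta_1-\theta_0)\,g[\theta_0,\theta_1]. \]
Since $|p^1-q|\ge1$, this forces $|p^1-q|\le CR|\theta_1-\theta_0|\le 2CR^{1-\eta}$. The functions $g[\theta_0,\theta_1],\Phi_2,\dots,\Phi_n$ of $a$ have uniformly independent gradients and bounded second derivatives. So the term is nonzero on a set of measure $O(R^{1-2n}/|p^1-q|)$. We sum over $p^1$ and over the $O(R^{2n})$ choices of $q,p^2,\dots,p^n$, and divide by $R^2$. This shows that $M_R(F_2)$ is $O(R^{-\eta})$ in $L^1(da)$.

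Thus $M_R(F)-M(F)$ is $O(R^{-\eta})$ in $L^1(da)$ if $\eta$ is small. These errors are summable along $R_j=j^{2/\eta}$, so \eqref{vague} holds almost everywhere along $R_j$. A countable dense family of Lipschitz $F$ gives this for all continuous $F$ simultaneously. Finally, the measure $M_R$ is $(R_j/R)^2M_{R_j}$ with $\tau$ dilated by $R_j/R$, and $R_{j+1}/R_j\to1$. This proves \eqref{vague}.

Now fix $\xi$ with this property. Let $t$ be uniform in $[R^2,2R^2]$, and let $U$ be a finite union of bounded intervals. Choose finitely many disjoint compact intervals $K_b\subset W_\xi$, and put
\[ c_b=\int_{K_b}\frac{d\theta}{2h},\qquad N_b=\#\{p:\theta(p)\in K_b,\ E_p\in t+U\}. \]
For every set $\mathcal S$ of indices and every $b_0\in\mathcal S$, the expectations in $t$ satisfy
\begin{equation}\label{moments}
\mathbb E\prod_{b\in\mathcal S}N_b\to\prod_{b\in\mathcal S}c_b|U|,\qquad
\mathbb E\,(N_{b_0}-1)\prod_{b\in\mathcal S}N_b\to c_{b_0}|U|\prod_{b\in\mathcal S}c_b|U|.
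\end{equation}
For $\mathbb E N_b$ this is a count of lattice points in a sector. Each of the other expectations is $R^{-2}$ times a sum over distinct $q,p^1,\dots,p^n$ with $E_q$ in $[R^2,2R^2]$, up to $O(1)$ at the endpoints. The summand is $f\big((E_{p^i}-E_q)_i\big)$, where
\[ f(y)=\int1_U(x)\prod_i1_U(x+y_i)\,dx. \]
This function is continuous, has compact support and has integral $|U|^{n+1}$. By (H2) its arguments are $y_i+\tilde h(\theta_i)-\tilde h(\theta_0)+o(1)$. The measure $M$ is absolutely continuous and invariant under translations of $y$, so \eqref{moments} follows from \eqref{vague}.

For nonnegative integers $N_b$ we have
\[ 0\le\prod_{\mathcal S}N_b-\prod_{\mathcal S}1_{\{N_b\ge1\}}\le\sum_{b_0\in\mathcal S}(N_{b_0}-1)\prod_{\mathcal S}N_b. \]
Let first $R\to\infty$, and then vary the $K_b$ so that $\max c_b\to0$ and $\sum c_b\to c$. By \eqref{moments}, for each fixed $j$,
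\[ \sum_{|\mathcal S|=j}\mathbb P(N_b\ge1\text{ for all }b\in\mathcal S)\to\frac{(c|U|)^j}{j!}. \]
The Bonferroni inequalities now give $\mathbb P(\text{all }N_b=0)\to e^{-c|U|}$. By (H1), the expected number of levels in $t+U$ not counted by any $N_b$ is $(c-\sum c_b)|U|+o(1)$. Hence $t+U$ contains no level with probability tending to $e^{-c|U|}$, and the expected number of levels in it tends to $c|U|$. By Kallenberg's criterion \cite[Theorem 4.7]{Ka}, these two limits for all such $U$ imply convergence in law to the Poisson process. A dyadic decomposition passes from $[R^2,2R^2]$ to $[0,T]$.
\end{proof}

\section{Van Vleck energies have Poisson pair correlation}

We begin with some facts about the polynomial solutions of \eqref{lame}. By Stieltjes' theorem \cite[\S6.8]{Sz}, those of degree $k$ correspond bijectively to the pairs $(n_1,n_2)$ of nonnegative integers with sum $k$. The polynomial $S$ attached to $(n_1,n_2)$ has $n_j$ simple zeros in $(\alpha_j,\alpha_{j+1})$. With $\nu$ its Van Vleck zero, put
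\[ Q(x)=\frac{x-\nu}{A(x)},\qquad C_1=[\alpha_1,\min(\nu,\alpha_2)],\qquad C_2=[\max(\nu,\alpha_2),\alpha_3]. \]
All zeros of $S$ lie in $C_1\cup C_2$, as recalled in \cite[\S2]{BMV}. Indeed, with $J=\prod|x-\alpha_j|^{2\rho_j}$ the function $JSS'$ vanishes at $\alpha_2$ and has derivative $J(S'^2+\mu QS^2)$, which is positive between $C_1$ and $C_2$.

The branch $\sqrt Q\sim1/x$ is the Cauchy transform of the probability measure $\pi^{-1}\sqrt{|Q|}\,dx$ on $C_1\cup C_2$. Let $\Theta(\nu)$ be the mass of $C_1$. It increases from $0$ to $1$ on $[\alpha_1,\alpha_3]$, and its derivative is the density found in \cite{BS}:
\[ \Theta'(\nu)=\frac1{2\pi}\int\frac{dx}{\sqrt{|(x-\nu)A(x)|}}, \]
where the integral is over the interval $(\alpha_j,\alpha_{j+1})$ that does not contain $\nu$. Thus $\Theta'$ is bounded below, and its only singularity is a logarithmic one at $\alpha_2$. In particular $\Theta$ is H\"older continuous of exponent $1/2$. Let $h$ be the inverse function of $\Theta$, and let $\theta_*=\Theta(\alpha_2)$.

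The set $W$ consists of the $\theta<\theta_*$ in the first copy of $(0,1)$ and the $\theta>\theta_*$ in the second. We label $(n_1,n_2)$ by a point of the first or the second lattice, namely
\begin{equation}\label{shift}
p=\begin{cases}(n_1+\rho_1,\ n_2+\rho_2+\rho_3-\frac12)&\text{if }n_1/k<\theta_*,\\[2pt] (n_1+\rho_1+\rho_2-\frac12,\ n_2+\rho_3)&\text{otherwise}.\end{cases}
\end{equation}
In both cases $r=r(p)$ satisfies $\mu_k=r^2-(\rho-\frac12)^2$. We write $E_p=\mu_k\nu$. Constants in this section are uniform for $\alpha=(\alpha_1,\alpha_2,\alpha_3)$ in compact sets.

Part (b) of the next lemma is the Bohr--Sommerfeld rule, obtained by Dunham's contour method \cite{Du}; compare \cite{MR}. We give the proof because we need uniformity near $0,\theta_*,1$.

\begin{lemma}\label{wkb}
{\rm(a)} For all $k\ge2$ we have $n_1=k\,\Theta(\nu)+O(\log k)$.

{\rm(b)} There is a smooth function $\tilde h$ of $(\theta,\alpha)$ on $W$ such that, if $\theta(p)$ has distance at least $d$ from $\{0,\theta_*,1\}$, where $k^{-1/2}\le d\le1/2$, then
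\[ E_p=r^2h(\theta(p))+\tilde h(\theta(p))+O(d^{-C}/k). \]
At such distances $\tilde h$, $1/\partial_\theta h$ and all derivatives of $h$ and $\tilde h$ in $(\theta,\alpha)$ of bounded order are $O(d^{-C})$.
\end{lemma}

\begin{proof}
Put $t=\sqrt{\mu_k}$, $b=\sum\rho_j/(x-\alpha_j)$ and $U=b'+b^2$. Then $\psi=S\sqrt J$ satisfies $\psi''=(t^2Q+U)\psi$.

(a) Let $e(x)$ be the distance from $x$ to $\{\alpha_1,\alpha_2,\alpha_3,\nu\}$. On $C_j$ we have $Q\le0$, $|Q|=O(1/e)$ and $U=O(e^{-2})$. Let $C_j'\subset C_j$ be the set where $t^2|Q|e^2$ exceeds a large constant. It is a union of a bounded number of intervals, and $1/e=O(t^2)$ on it. There $V=t^2|Q|-U$ is positive, and
\[ \sqrt V=t\sqrt{|Q|}+O(1/e),\qquad V'/V=O(1/e). \]
By Pr\"ufer's transformation, the number of zeros of $\psi$ in each of these intervals is $\pi^{-1}\int\sqrt V+O(1+\int|V'|/V)$. On $C_j\setminus C_j'$ the function $t\sqrt{|Q|}$ is $O(\min(1/e,t/\sqrt e))$, so its integral there is $O(\log k)$. Hence
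\[ n_1\ge t\,\Theta(\nu)-O(\log k),\qquad n_2\ge t\,(1-\Theta(\nu))-O(\log k). \]
Since $n_1+n_2=k=t+O(1)$, both inequalities are equalities.

(b) We may assume that $k$ exceeds any fixed power of $1/d$, since otherwise the expansion is trivial for large $C$. By (a) and the H\"older continuity of $\Theta$, the distance $d_1$ from $\nu$ to the $\alpha_j$ satisfies $1/d_1=O(d^{-2})$. Moreover $\nu<\alpha_2$ precisely in the first case of \eqref{shift}.

The function $Y=S'/S+b$ has simple poles in $C_1\cup C_2$, with positive residues of sum $k+\rho$. It satisfies $Y^2+Y'=t^2Q+U$. Consider the points of a large fixed disc at distance more than $d_1/10$ from $C_1\cup C_2$. On this connected set $Y'=O(td^{-C})$, so $Y/(t\sqrt Q)$ is close to $1$ throughout or to $-1$ throughout. The sign is $+$, because both functions are positive for real $x>\alpha_3$. Hence $Z=Y-t\sqrt Q$ is $O(d^{-C})$, and
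\[ Z=Y_0+\frac{U-Z'-Z^2}{2t\sqrt Q},\qquad Y_0=-\frac{Q'}{4Q}. \]
Using this identity twice, with Cauchy's estimates on slightly smaller sets, we get
\[ Y=t\sqrt Q+Y_0+\frac{U-Y_0'-Y_0^2}{2t\sqrt Q}+O(d^{-C}t^{-2}). \]

Integrate $Y\,dx/(2\pi i)$ along the curve at distance $d_1/2$ from $C_1$. If $\nu<\alpha_2$, the left side gives $n_1+\rho_1$ and $Y_0$ gives $0$. If $\nu>\alpha_2$, the left side gives $n_1+\rho_1+\rho_2$ and $Y_0$ gives $1/2$. In both cases the difference is $p_1$. Expanding $t$ in powers of $r$, we obtain
\[ \theta(p)=\Theta(\nu)+r^{-2}\Theta_1(\nu)+O(d^{-C}r^{-3}). \]
Here $\Theta$ and $\Theta_1$ are integrals of explicit algebraic functions over the same curve. So they and their derivatives in $(\nu,\alpha)$ are $O(d^{-C})$. Since $\Theta'$ is bounded below, we may solve for $\nu$. Multiplying by $\mu_k$ gives the result, with $\tilde h=-(\rho-\frac12)^2h-(\Theta_1/\Theta')\circ h$.
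\end{proof}

By (a), the Van Vleck energies have density
\begin{equation}\label{density}
c=\int_0^1\frac{d\theta}{2h(\theta)}.
\end{equation}
A dilation of $\alpha$ multiplies all of them by one constant, so we normalize
\[ \alpha=(\beta,\ \beta+\kappa,\ \beta+1),\qquad a=(\beta,\kappa)\in(0,\infty)\times(0,1). \]
Then $x=h(\theta,a)-\beta$ does not depend on $\beta$. Let $\omega(x,\kappa)$ be $\partial_\kappa h(\theta,a)$, expressed as a function of $x\in(0,1)\setminus\{\kappa\}$. Regularity will come from the following convexity.

\begin{lemma}\label{convex}
The derivative $\partial_x^2\omega$ is bounded below by a positive constant, locally uniformly in $\kappa\in(0,1)$.
\end{lemma}

\begin{proof}
Reflection gives $\omega(x,\kappa)=\omega(1-x,1-\kappa)$, so let $x>\kappa$ and $\beta=0$. Then
\[ 1-\Theta=\frac1\pi\int_x^1\sqrt{\frac{z-x}{z(z-\kappa)(1-z)}}\,dz. \]
Therefore $\omega=-\partial_\kappa\Theta/\partial_x\Theta$ is the mean of $(z-x)/(z-\kappa)$ on $(x,1)$ for the weight $\big(z(z-\kappa)(z-x)(1-z)\big)^{-1/2}$. The substitution
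\[ \operatorname{sn}^2(u\,|\,m)=\frac{(1-\kappa)(z-x)}{(1-x)(z-\kappa)},\qquad m=\frac{\kappa(1-x)}{(1-\kappa)x}, \]
turns this weight into a multiple of $du$. In terms of the complete elliptic integrals $K(m)$ and $E(m)$ we find $\omega=xf(m)/\kappa$ with $f=1-E/K$. Hence
\[ \partial_x^2\omega=\frac{\kappa f''(m)}{(1-\kappa)^2x^3}. \]
Legendre's formulas for $dK/dm$ and $dE/dm$ give $2m(1-m)f'=f^2-2mf+m$. So the Taylor coefficients of $f$ satisfy $f_0=0$, $f_1=1/2$ and
\[ 2jf_j=2(j-2)f_{j-1}+\sum_{i=1}^{j-1}f_if_{j-i}\qquad(j\ge2). \]
Thus $f_j>0$ for $j\ge1$, and $f_2=1/16$. Since $f$ is analytic on $[0,1)$, its series converges there by Pringsheim's theorem. Therefore $f''\ge1/8$.
\end{proof}

\begin{theo}\label{vanvleck}
Fix $\rho_1,\rho_2,\rho_3>0$. For Lebesgue almost every $0<\alpha_1<\alpha_2<\alpha_3$, the Van Vleck energies \eqref{energies} have Poisson pair correlation, with the density \eqref{density}.
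\end{theo}

\begin{proof}
Confine $a$ to a compact rectangle. Let $w$ and $f$ be nonnegative Lipschitz functions with compact supports in $(0,\infty)$ and $\R$ respectively, and put
\[ \Sigma_R=R^{-2}\sum_{p\ne q}w(E_q/R^2)f(E_p-E_q). \]
Only orders comparable to $R$ occur in this sum. We show that, for some $\eta>0$,
\begin{equation}\label{L1}
\Sigma_R=c^2\int w\int f+O(R^{-\eta/5})\quad\text{in }L^1(da).
\end{equation}

We have $2\nabla g=(1,\omega)/h$. So for $n=1$ the determinant of \eqref{rows} is
\[ -\frac{\partial_\theta h(\theta_1)\,D}{4h(\theta_0)h(\theta_1)^2},\qquad D=\omega(x_0)-\omega(x_1)-(x_0-x_1)\,\partial_x\omega(x_1), \]
where $x_i=h(\theta_i)-\beta$. Put $d=R^{-\eta}$. Choose a cutoff $0\le\chi(\theta_0,\theta_1,\kappa)\le1$ with Lipschitz constant $O(d^{-C})$, as follows. It vanishes unless $\theta_0,\theta_1$ lie in $W$, their distances from $\{0,\theta_*,1\}$ are at least $d$, and $|D|\ge d$. It equals $1$ when the same holds with $2d$. By Lemma \ref{wkb}, its support consists of $d^C$-regular points for large $R$.

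By Lemma \ref{convex}, for fixed $x_1$ the set where $|D|<2d$ consists of at most four intervals in $x_0$, of length $O(d^{1/2})$. Their images under $\Theta$ have length $O(d^{1/4})$. Hence, among the pairs $(q,p)$ of any two given orders, $O(R^2d^{1/4})$ have $\chi(\theta(q),\theta(p),\kappa)<1$. This set of pairs does not depend on $\beta$.

We bound their contribution to $\Sigma_R$. Suppose first that the orders $k,k'$ differ. Then $E_p-E_q$ is an affine function of $\beta$ whose slope has modulus $|\mu_k-\mu_{k'}|\asymp R|k-k'|$. It lies in a given bounded interval only on a set of $\beta$ of measure $O(1/(R|k-k'|))$. Summing over $k\neq k'$, we see that the pairs with $\chi<1$ contribute $O(d^{1/4}\log R)$ in $L^1(da)$. In the same way all pairs of different orders together contribute $O(\log R)$.

Suppose next that the orders are equal and $E_p-E_q=O(1)$. By Lemma \ref{wkb}(a) the two values of $n_1$ differ by $O(\log R)$. If $\theta(q)$ were at distance $2d$ or more from $\{0,\theta_*,1\}$, part (b) would give $|E_p-E_q|\ge Rd^C-d^{-C}$. This is impossible for small $\eta$ and large $R$. So pairs of equal order contribute $O(d\log R)$.

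We may therefore insert the factor $\chi$ in $\Sigma_R$, and then replace the energies by the expansion of Lemma \ref{wkb}(b). The last step changes each term by $O(d^{-C}/R)$, and affects only pairs with $E_q\asymp R^2$ and $E_p-E_q=O(1)$. By the bounds just proved it costs $O(d^{-C}R^{-1}\log R)$ in $L^1(da)$. We arrive at $M_R(F)$ with
\[ F=\chi\cdot w\big(\tau^2h(\theta_0)\big)\,f\big(y+\tilde h(\theta_1)-\tilde h(\theta_0)\big). \]
After multiplication by a cutoff in $a$, this function satisfies the hypotheses of Lemma \ref{count} with $\epsilon=d^C$. Moreover
\[ M(F)=\int w\int f\iint\frac{\chi\,d\theta_0\,d\theta_1}{4h(\theta_0)h(\theta_1)}=c^2\int w\int f+O(d^{1/4}). \]
This proves \eqref{L1} for small $\eta$.

It follows that $\Sigma_R$ converges almost everywhere along $R_j=j^{10/\eta}$, simultaneously for countable dense families of $w$ and $f$. Since $R_{j+1}/R_j\to1$, approximation of indicator functions from above and below gives \eqref{pair} with $T<E_i\le2T$ in place of $E_i\le T$. Dyadic summation completes the proof.
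\end{proof}

\section{The Lam\'e equation on a Liouville sphere}

A function on the unit sphere $S^2\subset\R^3$ has \textit{parity} $\gamma\in\{0,1\}^3$ if it is multiplied by $(-1)^{\gamma_j}$ when the $j$th coordinate changes sign. In this section $\rho_j=1/4+\gamma_j/2$.

The quantum asymmetric top is the operator $\sum\alpha_jL_j^2$ on $S^2$, where the $L_j$ are the angular momenta. Its eigenfunctions of parity $\gamma$ are products of Lam\'e functions $S(x)\prod|x-\alpha_j|^{\gamma_j/2}$, where $S$ is a polynomial solution of \eqref{lame}. The eigenvalue is $4\mu\nu$ plus a constant depending only on $\alpha$ and $\gamma$; see \cite{AB,GV} and \cite[Ch.~23]{WW}. Theorem \ref{vanvleck} therefore gives the following.

\begin{prop}
For almost every $(\alpha_1,\alpha_2,\alpha_3)$, the spectrum of the quantum asymmetric top has Poisson pair correlation in each parity class.
\end{prop}

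We turn to Laplacians. Fix any $0<\alpha_1<\alpha_2<\alpha_3$. Let $\Lambda$ be the compression of $\operatorname{diag}(\alpha_1,\alpha_2,\alpha_3)$ to the tangent planes of $S^2$. Its eigenvalues $x_1\in[\alpha_1,\alpha_2]$ and $x_2\in[\alpha_2,\alpha_3]$ are the sphero-conal coordinates, and its eigenvectors are tangent to the coordinate lines. For $s$ positive and analytic on $[\alpha_1,\alpha_3]$, the formula $\mathbf g_s(v,v)=|s(\Lambda)v|^2$ defines a real analytic metric on $S^2$. On an octant it reads
\[ \mathbf g_s=(x_2-x_1)(du_1^2+du_2^2),\qquad du_j=\frac{s(x_j)\,dx_j}{2\sqrt{|A(x_j)|}}. \]
It is thus a \textit{Liouville metric}, and its geodesic flow is integrable \cite{Ki}. For $s=1$ it is the round metric. For $s=\sqrt x$ it is the metric of the ellipsoid with semi-axes $\sqrt{\alpha_j}$.

The Laplace eigenfunctions of parity $\gamma$ are those of a mixed problem on the octant, which is a rectangle in $(u_1,u_2)$. The condition on a side where a coordinate equals $\alpha_j$ is Neumann's if $\gamma_j=0$ and Dirichlet's if $\gamma_j=1$. The variables separate into
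\begin{equation}\label{sep}
-\phi_1''+\lambda x_1\phi_1=\lambda\nu\phi_1,\qquad-\phi_2''-\lambda x_2\phi_2=-\lambda\nu\phi_2,
\end{equation}
with derivatives in $u_1$ and $u_2$. In the variable $x$ both become
\[ A\phi''+\Big(\frac{A'}2-\frac{As'}s\Big)\phi'=\frac\lambda4\,s^2(x-\nu)\phi, \]
which is the classical Lam\'e equation when $s=1$.

For $\lambda\ge0$, add the eigenvalues of index $n_1\ge0$ and $n_2\ge0$ of the two operators on the left of \eqref{sep}. These sums form the spectrum of $-\partial_{u_1}^2-\partial_{u_2}^2-\lambda(x_2-x_1)$. Each is nonnegative at $\lambda=0$ and decreases strictly to $-\infty$, so it vanishes exactly once. Hence the Laplace eigenvalues $\lambda$ of parity $\gamma$, with multiplicity, are indexed by the pairs $(n_1,n_2)$. For $\lambda>0$ the separation constant $\nu$ lies in $[\alpha_1,\alpha_3]$.

We use the Bohr--Sommerfeld rule in the following standard form \cite{Fe,CdV}. Let $V$ be smooth, even and $2L$-periodic, with $V''(0)>0$ and $V'>0$ on $(0,L)$. Consider $-\hbar^2\phi''+V\phi=\nu\phi$ on $[0,L]$, with conditions of types $\gamma',\gamma''\in\{0,1\}$ at $0$ and $L$. The eigenvalue of index $n\ge0$ satisfies
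\[ n+\sigma=\hbar^{-1}I(\nu)+\hbar\,\tilde I(\nu)+o(\hbar),\qquad I(\nu)=\frac1\pi\int_0^L\sqrt{(\nu-V)_+}\,du, \]
locally uniformly for $\nu>V(0)$, $\nu\ne V(L)$. Here $\tilde I$ is continuous in these ranges, $\sigma=1/4+\gamma'/2$ for $\nu<V(L)$, and $\sigma=(\gamma'+\gamma'')/2$ for $\nu>V(L)$. In addition, Sturm comparison gives $\hbar n=I(\nu)+o(1)$ uniformly for bounded $\nu$.

Now let $s_0$ be any positive analytic function on $[\alpha_1,\alpha_3]$. Choose $\varepsilon_j>0$ with $\varepsilon_j^{1/j}\to0$ and $\sum\varepsilon_j\alpha_3^j<\min s_0$, and put
\begin{equation}\label{random}
s(x)=s_0(x)+\sum_{j\ge0}\xi_j\varepsilon_jx^j,\qquad\xi\in\Xi.
\end{equation}

\begin{theo}\label{liouville}
For almost every $\xi$, and each parity $\gamma$, the Laplace eigenvalues of $(S^2,\mathbf g_s)$ of parity $\gamma$ have Poisson statistics. In particular their gaps obey the exponential law \eqref{gaps}.
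\end{theo}

\begin{proof}
We verify (H1)--(H3). With $Q,C_1,C_2$ as in \S3, the two actions are
\[ I_j(\nu)=\frac1{2\pi}\int_{C_j}s(x)\sqrt{|Q(x)|}\,dx,\qquad I=(I_1,I_2). \]
They are continuous on $[\alpha_1,\alpha_3]$, and $I_1(\alpha_1)=I_2(\alpha_3)=0$. Away from the $\alpha_j$ they are smooth, with $I_1'>0>I_2'$. So $\Theta=I_1/(I_1+I_2)$ is an increasing homeomorphism onto $[0,1]$, with $\Theta'>0$ away from the $\alpha_j$. Define $h$ by $h(\Theta(\nu))=(I_1+I_2)^{-2}$, so that
\begin{equation}\label{unit}
H(I(\nu),\xi)=1.
\end{equation}
Define $\theta_*=\Theta(\alpha_2)$, $W$ and the labels $p$ as in \S3. The actions and their $\nu$-derivatives are linear in $s$ and are given by contour integrals. Hence $W$ is open and $h$ has the required smoothness.

We apply the rule above to \eqref{sep}, with $\hbar=\lambda^{-1/2}$ and the potentials $x_1$ and $-x_2$. The Sturm estimate gives $(n_1,n_2)=\sqrt\lambda\,(I(\nu)+o(1))$. Thus $\lambda$ is asymptotic to the value of $H$ at $(n_1,n_2)$, and counting lattice points proves (H1).

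If $\theta(p)$ stays in a compact subset of $W_\xi$, the same estimate keeps $\nu$ away from the $\alpha_j$, on the side of $\alpha_2$ that corresponds to the lattice of $p$. The constants $\sigma$ are exactly the shifts in \eqref{shift}. Therefore
\[ p=\lambda^{1/2}I(\nu)+\lambda^{-1/2}\tilde I(\nu)+o(\lambda^{-1/2}), \]
where $\tilde I=(\tilde I_1,\tilde I_2)$. Write $H_j(\nu)$ for $\partial H/\partial p_j$ at $I(\nu)$. By homogeneity and \eqref{unit},
\[ H(p,\xi)=\lambda+H_1\tilde I_1+H_2\tilde I_2+o(1). \]
This proves (H2).

Differentiating \eqref{unit} in $\nu$ gives $H_1I_1'+H_2I_2'=0$, and Euler's identity gives $H_1I_1+H_2I_2=2$. Hence $H_1,H_2>0$. Differentiating \eqref{unit} in $\xi_m$ gives
\[ \partial_{\xi_m}g\big(\Theta(\nu),\xi\big)=\varepsilon_m\int\mathcal K(\nu,x)\,x^m\,dx, \]
where
\[ \mathcal K(\nu,x)=-\frac{H_j(\nu)}{4\pi}\sqrt{\frac{|x-\nu|}{|A(x)|}}\ \text{ on }C_j,\qquad\mathcal K(\nu,x)=0\ \text{ off }C_1\cup C_2. \]
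Since $\Theta'>0$, we may use $\nu$-derivatives in place of $\theta$-derivatives in (H3). A linear relation would then give a distribution
\[ \sum_i\sum_{j=0}^2c_{ij}\,\partial_\nu^j\mathcal K(\nu_i,\cdot) \]
of compact support that annihilates all polynomials, and is therefore zero. Here the $\nu_i$ are distinct and differ from $\alpha_1,\alpha_2,\alpha_3$. Suppose some $c_{ij}\ne0$, with $j$ maximal for this $i$. Near $\nu_i$ the terms belonging to the other points are smooth. The terms belonging to $\nu_i$ vanish on one side of $\nu_i$, and on the other side their sum is asymptotic to a nonzero multiple of $|x-\nu_i|^{1/2-j}$. This sum is not smooth, so the distribution cannot be zero. Hence (H3) holds, and Theorem \ref{criterion} applies to each of the eight parities.
\end{proof}

\section{Remarks and a conjecture}

The $\varepsilon_j$ in \eqref{random} can be as small as we like. So there are real analytic metrics satisfying \eqref{gaps} in every parity class arbitrarily close to the round sphere, and to any triaxial ellipsoid. Some exceptional set is unavoidable in Theorem \ref{liouville}, since the round sphere belongs to the family. The parities must also be separated. Those with $(\gamma_2,\gamma_3)=(0,1)$ and $(1,0)$ and the same $\gamma_1$ have the same first lattice in \eqref{shift}, and the corresponding levels nearly coincide.

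Theorem \ref{criterion} also gives a full Poisson law for the Van Vleck zeros themselves. Fix any $\alpha_j$ and $\rho_j$, and let $s$ be as in \eqref{random}. Then the numbers $\mu_k\,s(\nu_i^{(k)})$ almost surely have Poisson statistics. Indeed, (H1) and (H2) hold for the function $s\circ h$ by Lemma \ref{wkb}, and (H3) is Hermite interpolation. The same argument with $h=s(\theta)$, for a random analytic $s$ on $[0,1]$, proves the Poisson law in the lattice point problem of Sinai and Major for random analytic arcs.

Lemma \ref{count} needs $2n$ parameters to control tuples of $n+1$ levels, whereas the top and the ellipsoid have only two parameters up to scale. For this reason Theorem \ref{vanvleck} stops at pair correlation, and Theorem \ref{liouville} makes no assertion about the ellipsoids themselves. Following Berry and Tabor, we conjecture that for almost every $(\alpha_1,\alpha_2,\alpha_3)$ both the Van Vleck energies \eqref{energies} and the spectrum of the ellipsoid in each parity class have Poisson statistics.

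\end{document}
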